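\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{A Nash--Kuiper theorem for symmetric differential forms\\ of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every continuous symmetric differential form of odd degree $d\geq 3$ on a compact $n$-manifold is a sum of $(1+o(1))\,n^{d-1}/(d-1)!$ powers $(\dd f_i)^d$ with $f_i$ of class $C^1$. The same holds in even degree when the powers carry signs. The exponent $d-1$ is optimal, and it is one less than smooth functions require. The constant is optimal among maps satisfying a maximal rank condition. For cubic forms we also prove flexibility with a single normal direction. As an application, every compact statistical $n$-manifold is a $C^1$ statistical model on $(1/2+o(1))\,n^2$ outcomes.
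\end{abstract}

\section{Introduction}

This paper concerns maps $f=(f_1,\ldots,f_q)\colon M\to\R^q$ of class $C^1$ that solve the equation
\begin{equation}\label{eq:main}
\sum_{i=1}^q \sigma_i\,(\dd f_i)^d=g .
\end{equation}
Here $M$ is a compact smooth manifold of dimension $n\geq2$, possibly with boundary, and the signs $\sigma_i\in\{\pm1\}$ are fixed. The right hand side is a continuous \emph{symmetric form of degree $d$}, that is, a continuous function on $TM$ that restricts to a homogeneous polynomial of degree $d$ on each tangent space. We say that a solution of \eqref{eq:main} \emph{induces} $g$. When $d$ is odd the signs can be absorbed into the $f_i$. We write
\[
s_j=\binom{n+j-1}{j}=\big(1+O_j(1/n)\big)\frac{n^j}{j!}
\]
for the dimension of the space of forms of degree $j$ in $n$ variables, so that \eqref{eq:main} consists of $s_d$ equations in $q$ unknowns.

When $d=2$ and all signs are positive, \eqref{eq:main} is the equation for isometric immersions. A generic metric has no smooth solution unless $q\geq s_2$. Nash \cite{Na1} and Kuiper \cite{Ku} proved that $C^1$ solutions nevertheless exist with $q$ linear in $n$, which is the order of magnitude already needed on a single tangent space. We prove that the corresponding drop in dimension occurs in every degree.

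\begin{thm}\label{thm:simple}
Fix an odd $d\geq3$. The least $q$ such that every continuous form of degree $d$ on every compact $n$-manifold is induced by a $C^1$ map into $\R^q$ satisfies
\[
\frac{n^{d-1}}{d!}\;\leq\; q\;\leq\;(1+o(1))\,\frac{n^{d-1}}{(d-1)!}\qquad\text{as } n\to\infty .
\]
\end{thm}

\begin{thm}\label{thm:cubic}
If $M$ immerses in $\R^m$ and $m\geq4$, then every continuous cubic form on $M$ is a sum of $\binom{m+2}{2}+1$ cubes of differentials of $C^1$ functions.
\end{thm}

Section~\ref{sec:results} contains more precise statements, which also cover even degrees and give uniform approximation by embeddings. We first describe the background of the problem.

\subsection{Motivation}

At a single point, \eqref{eq:main} is Waring's problem for polynomials. A count of parameters shows that a general form needs at least $s_d/n$ summands. By the theorem of Alexander and Hirschowitz \cite{AH}, a general complex form of degree $d\geq 3$ needs exactly $\lceil s_d/n\rceil$ summands, apart from a few exceptional cases. A count of jets, on the other hand, shows that smooth solutions of \eqref{eq:main} need $s_d$ summands. The requirement that the linear forms be differentials of smooth functions thus costs a factor of $n$. Gromov discusses the connection between Waring's problem and Nash's theorems in \cite[Section 2.1]{Gr2}. The question addressed here is whether this factor of $n$ disappears in the class $C^1$, as it does for $d=2$.

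The cubic case also arises in statistics. A family of positive probability distributions $\pi=(\pi_1,\ldots,\pi_N)$ parametrized by $M$ determines the Fisher metric and the Amari--Chentsov tensor
\begin{equation}\label{eq:stat}
\mathfrak g=\sum_i\frac{(\dd\pi_i)^2}{\pi_i},\qquad T=\sum_i\frac{(\dd\pi_i)^3}{\pi_i^2}.
\end{equation}
A manifold equipped with a Riemannian metric and a cubic form is called a \emph{statistical manifold}. Questions of Lauritzen and Amari ask which of these come from families of distributions, and in particular from families on a finite set; see \cite{Le,AJLS}. One would then like to know how many outcomes are needed.

\subsection{Previous related results}

Gromov extended Nash's existence theory \cite{Na1,Na2} to forms of degree $d>2$ in \cite{Gr1}; see especially Section 3.1.4 there. L\^e \cite{Le} proved that every compact smooth or $C^1$ statistical manifold has the form \eqref{eq:stat} for some finite $N$. The general existence bounds for \eqref{eq:main} that we know of grow at least like $n^d$, as must any bound obtained from smooth solutions. We are not aware of an earlier general existence theorem for $d\geq3$ in the overdetermined range $q<s_d$.

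For quadratic forms the theory of rough solutions is much further developed. It includes indefinite targets \cite[Section 2.4.9]{Gr1}, pairs of metrics in the work of D'Ambra and Datta \cite{DD1,DD2}, and H\"older continuity of the derivative \cite{CDS,CHI,In}.

\subsubsection{Main difficulties}

A rapid oscillation of $f$ in the direction $y\in\R^q$ leaves the induced form unchanged to first order exactly when $\sum_i\sigma_iy_i(\dd f_i)^{d-1}=0$. To cancel the oscillating terms of second order, one also wants the forms $(\dd f_i)^{d-1}$ to span all forms of degree $d-1$. For $d=2$ this says that $f$ is an immersion, which is automatic when the induced form is positive definite. For $d\geq3$ the equation does not enforce the spanning condition, and in odd degree it does not even bound $\dd f$. An iteration that has to remove a large error may therefore leave the region where it is defined.

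A second difficulty appears when there is only one direction $y$ of oscillation. The quadratic effect of the oscillation is then always divisible by one fixed form of degree $d-2$, so it cannot cancel a general error.

\subsection{Main results and new ideas}\label{sec:results}

Following Gromov, we call a $C^1$ map $f$ \emph{regular} if the forms $(\dd f_i)^{d-1}$ span the forms of degree $d-1$ at every point. A regular map has $q\geq s_{d-1}$, and $q-s_{d-1}$ plays the part of the codimension.

\begin{thm}[Approximation Theorem]\label{thm:approx}
For $d\geq3$ and $n\geq2$ there is an even integer $q(n,d)$, with
\[
q(n,d)=(1+o(1))\,\frac{n^{d-1}}{(d-1)!}\qquad\text{as }n\to\infty\text{ for fixed }d,
\]
that has the following property. Let $q\geq q(n,d)$. If $d$ is even, assume that each sign occurs at least $q(n,d)/2$ times among the $\sigma_i$. Then for every continuous form $g$ of degree $d$ on $M$, every continuous $f_0\colon M\to\R^q$ and every $\ep\in(0,1]$, there is a regular $C^1$ embedding $F\colon M\to\R^q$ that induces $g$ and satisfies $\|F-f_0\|_{C^0}<\ep$. If $f_0$ is smooth, $\|\dd F\|_{C^0}$ can be bounded independently of $\ep$.
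\end{thm}

For cubic forms we prove a perturbative theorem in codimension one.

\begin{thm}\label{thm:codim}
Let $d=3$, and let $w\colon M\to\R^m$ be a smooth regular map inducing $g_0$. For every $\ep>0$ there is $\eta>0$ such that every continuous cubic form $g$ with $\|g-g_0\|_{C^0}\leq\eta$ is induced by a regular $C^1$ map $F\colon M\to\R^{m+1}$ with $\|F-(w,0)\|_{C^1}<\ep$.
\end{thm}

On a ball in $\R^n$ one can take $w=(x_i+x_j)_{i\leq j}$, for which $m=s_2$. The next theorem shows that the additional coordinate cannot then be omitted within the class of regular maps.

\begin{thm}\label{thm:lower}
Let $d\geq3$ and $n\geq2$.
\begin{enumerate}
\item[(a)] If $q<s_d/n$, some smooth form on $M$ is not induced by any $C^1$ map into $\R^q$.
\item[(b)] If $q<s_d$, a generic smooth form is not induced on any nonempty open set by a smooth map into $\R^q$.
\item[(c)] If $F$ is $C^1$, induces a smooth form, and the $(\dd F_i)^{d-1}$ are linearly independent at an interior point, then $F$ is smooth near that point.
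\item[(d)] If $d$ is even and $n\geq d$, some sum of $d$-th powers of linear forms on $\R^n$ is not a sum of fewer than $\binom nd$ such powers.
\end{enumerate}
\end{thm}

Parts (b) and (c) have the following consequence for a generic smooth $g$. If the forms $(\dd F_i)^{d-1}$ of a $C^1$ solution have the maximal rank $\min(q,s_{d-1})$ at even one point, then $q\geq s_{d-1}+1$. The constant $1/(d-1)!$ in Theorem~\ref{thm:approx} is therefore optimal among such maps. For unrestricted $C^1$ maps we determine the exponent of $n$, but the constant only up to the factor $d$ in Theorem~\ref{thm:simple}. Part (d) shows that Theorem~\ref{thm:approx} needs both signs in even degree, even if $g$ is assumed to be a sum of powers.

Our last result is the application to statistical manifolds.

\begin{thm}\label{thm:stat}
Let $\mathfrak g$ be a continuous Riemannian metric and $T$ a continuous cubic form on $M$. Then there is a $C^1$ embedding $\pi$ of $M$ into the open probability simplex on
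\[
N=q(n,3)+6n+5=(1/2+o(1))\,n^2
\]
outcomes for which \eqref{eq:stat} holds.
\end{thm}

Since $T$ in \eqref{eq:stat} is a sum of $N$ cubes, at least $n^2/6$ outcomes are needed in general.

To avoid the first difficulty above, we never correct a large error. By homogeneity it suffices to induce all small forms, and for this we start from a regular map that induces the form $0$. The main task is to find such a map with hardly more than $s_{d-1}$ components. Cancelling the components in pairs would lose a factor of $2$, and working in the coordinates of an immersion into $\R^{2n}$ would lose a factor of $2^{d-1}$. We instead use an identity among $d$-th powers in a bounded number of variables in which almost no term is wasted. Copies of this identity are assembled by means of R\"odl's covering theorem \cite{Ro} and transferred to $M$ by general position. The iteration that follows is Nash's, with a corrugation of Kuiper's type.

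For the second difficulty we use oscillations with a prescribed third moment. They combine the frequencies $1$ and $2$, and their variance is absorbed by a larger quadratic error that is kept in reserve. Isett \cite{Is} used this device to cancel an energy flux together with a Reynolds stress in the Euler equations.

\subsection{Outline}

Section~\ref{sec:jets} introduces balanced jets and two general tools. The Main Lemma, a perturbation result near balanced jets, is stated in Section~\ref{sec:ML} and proved in Section~\ref{sec:MLproof}. Section~\ref{sec:codim} proves Theorems~\ref{thm:codim} and \ref{thm:cubic}. Section~\ref{sec:proofs} proves Theorems~\ref{thm:approx}, \ref{thm:lower} and \ref{thm:stat}. Theorem~\ref{thm:simple} follows from Theorems~\ref{thm:approx} and \ref{thm:lower}(a).

\subsection{Notation}

Norms of tensors refer to a fixed smooth Riemannian metric on $M$, and $\|\cdot\|$ is the supremum norm. We write $S^j_x$ for the space of homogeneous polynomials of degree $j$ on $T_xM$. It is spanned by the $j$-th powers of covectors. The differential of a map $M\to\R^q$ is a section of the bundle $E=(T^*M)^{\oplus q}$, whose elements $A=(a_1,\ldots,a_q)$ we call \emph{jets}. We set
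\[
h(A)=\sum_i\sigma_ia_i^d,
\]
so that \eqref{eq:main} reads $h(\dd f)=g$. For $y\in\R^q$ and a covector $\xi$ we put $y\otimes\xi=(y_1\xi,\ldots,y_q\xi)$. For a compact set $\KK\subseteq E$, we let $\KK_r$ be the compact set of jets within distance $r$ of an element of $\KK$ in the same fiber. The mean of a $2\pi$-periodic function of $\theta$ is denoted by $\langle\cdot\rangle$. If $M$ has a boundary, transversality and embedding theorems are applied on its double.

\section{Regular and Balanced Jets}\label{sec:jets}

For $A\in E_x$ and $y\in\R^q$ define
\[
L_A(y)=\sum_i\sigma_i\,y_i\,a_i^{d-1}\in S_x^{d-1},\qquad Q_A(y)=\sum_i\sigma_i\,y_i^2\,a_i^{d-2}\in S_x^{d-2}.
\]
For $A$, $\xi$ and $y$ in bounded sets, the binomial theorem gives
\begin{equation}\label{eq:expand}
h(A+y\otimes\xi)=h(A)+d\cdot\xi\,L_A(y)+\binom d2\xi^2\,Q_A(y)+O(|y|^3).
\end{equation}

\begin{defn}
A jet $A\in E_x$ is {\bf regular} if $L_A$ is onto $S^{d-1}_x$. It is {\bf balanced} if it is regular and every element of $S_x^{d-2}$ is a finite sum of forms $Q_A(\nu)$ with $\nu\in\ker L_A$.
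\end{defn}

The regular jets form an open set. On this set the right inverse $J_A=L_A^*(L_AL_A^*)^{-1}$ and the orthogonal projection onto $\ker L_A$ depend smoothly on $A$.

All corrections to our maps will be made with the following standard construction.

\begin{lem}[Corrugation]\label{lem:corr}
Let $f\colon M\to\R^q$, $\psi\colon M\to\R$ and $y\colon M\times(\R/2\pi\Z)\to\R^q$ be smooth, with $\langle y(x,\cdot)\rangle=0$ for all $x$. Then there are smooth maps $f^\lambda$ such that, uniformly as $\lambda\to\infty$,
\[
f^\lambda=f+O(\lambda^{-1}),\qquad \dd f^\lambda(x)=\dd f(x)+y(x,\lambda\psi(x))\otimes\dd\psi(x)+O(\lambda^{-1}).
\]
\end{lem}
\begin{proof}
The function $Y(x,\theta)=\int_0^\theta y(x,\theta')\,\dd\theta'$ is smooth and periodic in $\theta$. Take $f^\lambda(x)=f(x)+\lambda^{-1}Y(x,\lambda\psi(x))$.
\end{proof}

The second tool converts a spanning property of constant covectors into a spanning property on $M$. For a $k$-tuple $X$ of covectors, let $S^j[X]$ be the space of homogeneous polynomials of degree $j$ in the entries of $X$.

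\begin{lem}[General position]\label{lem:gp}
Suppose there are $k$-tuples $X_1,\ldots,X_P$ of covectors on $\R^n$ such that $\sum_\beta S^j[X_\beta]$ contains all forms of degree $j$. Then there are smooth maps $\phi_1,\ldots,\phi_{P+n}\colon M\to\R^k$ such that
\[
\sum_{\beta=1}^{P+n}S^j[\dd\phi_\beta(x)]=S^j_x\qquad\text{for every }x\in M.
\]
\end{lem}
\begin{proof}
Let $W$ be the space of $k$-tuples of covectors on $\R^n$. Let $Z_0\subseteq W^P$ and $Z\subseteq W^{P+n}$ be the sets where the spanning property fails. Both are algebraic, since they are defined by a rank condition. By hypothesis $Z_0\neq W^P$, so $Z_0$ has empty interior. The projection of $Z$ onto any $P$ of the factors lies in $Z_0$.

Write $Z$ as a finite union of smooth submanifolds, and suppose that one of them has codimension $c\leq n$. Its tangent space at a point projects isomorphically onto the coordinate subspace obtained by deleting some $c$ scalar coordinates. These coordinates belong to at most $n$ of the factors $W$. The projection onto $P$ of the other factors is then a submersion at that point, so $Z_0$ has an interior point. This contradiction shows that $Z$ has codimension at least $n+1$.

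By Thom's transversality theorem, applied in each chart of a finite atlas, the differential of a generic map $M\to(\R^k)^{P+n}$ avoids $Z$.
\end{proof}

Taking $k=1$ and $P=s_j$, we obtain $s_j+n$ smooth functions on $M$ whose differentials have $j$-th powers spanning $S^j_x$ at every point.

\section{The Main Lemma}\label{sec:ML}

The following lemma removes any sufficiently small error near a balanced jet. Its constants depend only on a compact set of first derivatives, which will allow us to apply it to rapidly oscillating maps.

\begin{lem}[Main Lemma]\label{lem:main}
Let $\KK\subseteq E$ be a compact set of balanced jets. There are constants $\delta_*>0$ and $C_*$ with the following property. Suppose that $f\colon M\to\R^q$ is smooth, that $\dd f$ takes values in $\KK_{\delta_*}$, and that $g$ is a continuous form with
\[
\|g-h(\dd f)\|\leq\delta,\qquad 0<\delta\leq\delta_* .
\]
Then for every $\ep>0$ there is a regular $C^1$ map $F$ such that
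\[
h(\dd F)=g,\qquad\|F-f\|\leq\ep,\qquad\|\dd F-\dd f\|\leq C_*\delta^{1/2}.
\]
\end{lem}

\section{Proof of the Main Lemma}\label{sec:MLproof}

We say that finitely many vectors \emph{positively span} a vector space if every element is a combination of them with non-negative coefficients. Equivalently, $0$ is an interior point of their convex hull. This is an open condition. All constants in this section depend only on $\KK$ and on the choices made in Section~\ref{sec:decomp}.

\subsection{Decomposing the error}\label{sec:decomp}

Let $A_0\in\KK$. Since $A_0$ is balanced, finitely many forms $Q_{A_0}(\nu)$ with $\nu\in\ker L_{A_0}$ positively span $S^{d-2}$. Projecting these vectors $\nu$ onto $\ker L_A$ gives smooth vector functions of $A$ with the same property near $A_0$. We multiply them by a cutoff function that is positive at $A_0$ and cover $\KK$ by finitely many of the sets where the cutoffs are positive. This produces an open set $\UU\supseteq\KK$ of regular jets and finitely many smooth maps $\nu\colon\UU\to\R^q$ such that, for every $A\in\UU$, we have $\nu(A)\in\ker L_A$ and the forms $Q_A(\nu(A))$ positively span $S^{d-2}$.

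Choose also finitely many smooth functions $\psi$ such that the $(\dd\psi)^2$ span $S^2_x$ at every point. List all pairs $(\psi,\nu)$ as $(\psi_j,\nu_j)$, $1\leq j\leq p$, and set
\[
\xi_j=\dd\psi_j,\qquad e_j(A)=\binom d2\xi_j^2\,Q_A(\nu_j(A)).
\]
Every form of degree $d$ is a sum of products $\xi_j^2\,b$ with $b\in S^{d-2}$. Hence the $e_j(A)$ positively span $S^d_x$ for each $A\in\UU\cap E_x$.

In particular the linear map $c\mapsto\sum_jc_je_j(A)$ is onto, so it has a right inverse $\Lambda(A)$ depending smoothly on $A$. Its kernel contains a vector with positive entries, because $-\sum_je_j(A)$ is a non-negative combination of the $e_j(A)$. By local projection onto the kernel and a partition of unity, there are smooth functions $\mu_j>0$ on $\UU$ with $\sum_j\mu_je_j=0$.

Fix $r>0$ with $\KK_{2r}\subseteq\UU$. If $C_0$ is large enough, then for all $A\in\KK_{2r}\cap E_x$ and $D\in S_x^d$ with $|D|\leq2\delta$, the numbers $c_j=\Lambda_j(A)D+C_0\delta\mu_j(A)$ satisfy
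\begin{equation}\label{eq:decomp}
D=\sum_jc_j\,e_j(A),\qquad 0<c_j\leq C\delta .
\end{equation}

\subsection{One stage of the iteration}

\begin{prop}\label{prop:stage}
There are $\delta_1>0$ and $C_1$ such that the following holds. If $f$ is smooth, $\dd f$ takes values in $\KK_r$, and $\|g-h(\dd f)\|\leq\delta$ with $0<\delta\leq\delta_1$, then there is a smooth $\tilde f$, arbitrarily close to $f$ in $C^0$, with
\[
\|\dd\tilde f-\dd f\|\leq C_1\delta^{1/2},\qquad\|g-h(\dd\tilde f)\|\leq\delta/4 .
\]
\end{prop}
\begin{proof}
Choose a smooth form $D$ within $\delta/8$ of $g-h(\dd f)$. By \eqref{eq:decomp} we can write $D=\sum_jc_je_j(\dd f)$ with smooth functions $0<c_j\leq C\delta$. Starting from $f^{(0)}=f$, we construct smooth maps $f^{(1)},\ldots,f^{(p)}$ with $\|\dd f^{(j)}-\dd f^{(j-1)}\|\leq C\delta^{1/2}$. For small $\delta_1$ this keeps all the differentials in $\KK_{2r}$.

Given $f^{(j-1)}$, write $A=\dd f^{(j-1)}(x)$, $\nu=\nu_j(A)$ and $\xi=\xi_j(x)$, and define
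\[
y(x,\theta)=\sqrt{2c_j}\,\nu\cos\theta+c_j\,z\cos2\theta,\qquad z=-\frac1d\binom d2J_A\big(\xi\,Q_A(\nu)\big).
\]
This function is smooth, has mean zero, and is $O(\delta^{1/2})$. Since $L_A(\nu)=0$,
\[
d\cdot\xi\,L_A(y)=-c_j\,e_j(A)\cos2\theta,\qquad\binom d2\xi^2Q_A(y)=2c_j\,e_j(A)\cos^2\theta+O(\delta^{3/2}).
\]
As $2\cos^2\theta-\cos2\theta=1$, the expansion \eqref{eq:expand} yields
\[
h(A+y\otimes\xi)=h(A)+c_j\,e_j(A)+O(\delta^{3/2})\qquad\text{for all }\theta .
\]
We also have $e_j(A)=e_j(\dd f)+O(\delta^{1/2})$. Apply Lemma~\ref{lem:corr} with the phase $\psi_j$, taking $\lambda$ so large that its error terms are at most $\delta^{3/2}$. The resulting map $f^{(j)}$ obeys the required bound on its differential, and
\[
h(\dd f^{(j)})=h(\dd f^{(j-1)})+c_j\,e_j(\dd f)+O(\delta^{3/2}).
\]
Summing over $j$ shows that $\tilde f=f^{(p)}$ satisfies $\|g-h(\dd\tilde f)\|\leq\delta/8+C\delta^{3/2}$, which is at most $\delta/4$ for small $\delta_1$. Larger frequencies make $\|\tilde f-f\|$ as small as we wish.
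\end{proof}

\subsection{Verifying the conclusions of the Main Lemma}

Choose $\delta_*\leq\delta_1$ with $\delta_*+2C_1\delta_*^{1/2}\leq r$. Apply Proposition~\ref{prop:stage} repeatedly, with $4^{-k}\delta$ in place of $\delta$ and with a $C^0$ change of at most $2^{-k-1}\ep$ at stage $k\geq0$. The changes of the differential sum to at most $2C_1\delta^{1/2}$. Thus the differential lies in $\KK_r$ at the start of each stage, and the maps converge in $C^1$. The limit $F$ satisfies $h(\dd F)=g$ and the stated bounds with $C_*=2C_1$. It is regular because $\KK_r\subseteq\UU$. \qed

\section{Extension to codimension one for cubic forms}\label{sec:codim}

In this section $d=3$, and we take all signs to be positive. A jet whose kernel $\ker L_A$ is a line is never balanced, so Theorem~\ref{thm:codim} requires a different iteration.

\subsection{The relaxed equation}

Let $w$ be as in Theorem~\ref{thm:codim}. Write jets of maps into $\R^{m+1}$ as $A=(B,a)$, where $B$ has $m$ entries and $a$ is a covector, and put $A_0=(\dd w,0)$. Fix smooth functions $\psi_1,\ldots,\psi_p$ such that the cubes of $\xi_j=\dd\psi_j$ span $S^3_x$ everywhere. Implied constants below depend only on $w$ and the $\psi_j$.

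For $A$ near $A_0$ the jet $B$ is regular, and $\ker L_A$ contains the vector
\[
\nu(A)=(\bar\nu(A),1),\qquad\bar\nu(A)=-J_B(a^2).
\]
Define the covector
\[
b(A)=Q_A(\nu(A))=a+Q_B(\bar\nu(A)).
\]
The last term is smooth in $B$ and is a homogeneous polynomial of degree four in $a$. Therefore, when $|A-A_0|=O(\rho)$ with $\rho$ small,
\begin{equation}\label{eq:bbounds}
\bar\nu(A)=O(\rho^2),\qquad b(A)=O(\rho),\qquad\partial_A\big(b(A)-a\big)=O(\rho^3),
\end{equation}
where $\partial_A$ is the derivative along the fiber of $E$.

For a quadratic form $R$ we set
\[
H(A,R)=h(A)+3R\,b(A).
\]
The form $R$ records the variance of the oscillations that remain to be added. We will keep $R$ of size $\delta^2$ and the error $g-H(\dd f,R)$ of size $\delta^3$, and let $\delta$ tend to zero.

\subsection{Oscillations with a prescribed third moment}

The function $\sqrt{3/2}\,(\cos\vartheta\cos\theta+\sin\vartheta\cos2\theta)$ of $\theta$ is bounded by $2$. Its mean is $0$, its second moment is $3/4$, and its third moment is $\frac34(3/2)^{3/2}\cos^2\vartheta\sin\vartheta$. The last expression is a local diffeomorphism at $\vartheta=0$. After scaling, we obtain $\kappa_0>0$ such that for $\delta>0$ and $|c|\leq\kappa_0\delta^3$ there is a periodic function $t(\theta)$, depending smoothly on $c$, with
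\begin{equation}\label{eq:profile}
|t|\leq2\delta,\qquad\langle t\rangle=0,\qquad\langle t^2\rangle=v:=\tfrac34\delta^2,\qquad\langle t^3\rangle=c .
\end{equation}

\begin{lem}\label{lem:cubicstep}
Let $0<\delta\leq\rho$ with $\rho$ sufficiently small. Let $|A-A_0|\leq\rho$, let $\xi$ be one of the $\xi_j$, and let $R=\sum_ir_i\xi_i^2$ with $0\leq r_i\leq\delta^2$. With $t$ as in \eqref{eq:profile}, put $R'=R-v\xi^2$ and
\[
y=t\,\nu(A)+(z,0),\qquad z=-J_B\Big((t^2-v)\,\xi\,b(A)+\tfrac13(t^3-c)\,\xi^2+t\,R'\Big).
\]
Then $\langle y\rangle=0$, $|y|\leq3\delta$, and for all $\theta$
\[
H(A+y\otimes\xi,R')=H(A,R)+c\,\xi^3+O(\rho^3\delta^3).
\]
\end{lem}
\begin{proof}
The mean vanishes by \eqref{eq:profile}. By \eqref{eq:bbounds} and $\delta\leq\rho$ we have $z=O(\rho\delta^2)$, so the first $m$ entries of $y$ are $O(\rho^2\delta)$. In particular $|y|\leq3\delta$ for small $\rho$. In degree three the expansion \eqref{eq:expand} is the identity
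\[
h(A+y\otimes\xi)-h(A)=3\xi\,L_A(y)+3\xi^2Q_A(y)+\xi^3\sum_iy_i^3 .
\]
Write $b=b(A)$. Since $L_A(\nu(A))=0$, we have $L_A(y)=L_B(z)$. From \eqref{eq:bbounds} we also obtain
\begin{align*}
Q_A(y)&=t^2b+O\big(|t|\,|\bar\nu|\,|z|+|z|^2\big)=t^2b+O(\rho^3\delta^3),\\
\sum_iy_i^3&=t^3+O(\rho^6\delta^3),\\
b(A+y\otimes\xi)&=b+t\xi+O(\rho^3\delta).
\end{align*}
As $R'=O(\delta^2)$, it follows that, up to an error $O(\rho^3\delta^3)$,
\begin{align*}
H(A+y\otimes\xi,R')-H(A,R)&=3\xi L_B(z)+3t^2\xi^2b+t^3\xi^3+3R'(b+t\xi)-3Rb\\
&=3\xi L_B(z)+3(t^2-v)\xi^2b+t^3\xi^3+3t\xi R' .
\end{align*}
By the definition of $z$, the last line equals $c\,\xi^3$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Let $\gamma=\sum_j\xi_j^2$. Choose $\kappa>0$ such that every smooth cubic form of norm at most $2\kappa$ equals $\sum_jc_j\xi_j^3$ with smooth coefficients $|c_j|\leq\kappa_0$. Call a smooth map $f\colon M\to\R^{m+1}$ \emph{$\delta$-admissible} if
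\[
\|g-H(\dd f,\delta^2\gamma)\|\leq\kappa\delta^3 .
\]
Set $C_2=p\,(3\max_j\|\xi_j\|+1)$. For a small $\rho\leq\ep/2$ to be fixed below, put $\delta_0=\rho/(2C_2)$ and $\eta=\kappa\delta_0^3$. Since $b(A_0)=0$, the map $(w,0)$ is $\delta_0$-admissible whenever $\|g-g_0\|\leq\eta$.

Suppose that $\delta=2^{-k}\delta_0$, that $f$ is $\delta$-admissible, and that
\begin{equation}\label{eq:stay}
\|\dd f-A_0\|\leq\rho-2C_2\delta .
\end{equation}
This holds for $k=0$ and $f=(w,0)$. Choose a smooth form $D$ within $\kappa\delta^3/16$ of $g-H(\dd f,\delta^2\gamma)$, and write $D=\sum_jc_j\xi_j^3$ with smooth $|c_j|\leq\kappa_0\delta^3$. Let
\[
R_j=\delta^2\gamma-\tfrac34\delta^2\sum_{i\leq j}\xi_i^2,\qquad\text{so that}\qquad R_0=\delta^2\gamma,\quad R_p=(\delta/2)^2\gamma .
\]
Starting from $f^{(0)}=f$, apply Lemma~\ref{lem:corr} with the phase $\psi_j$ to the function $y$ that Lemma~\ref{lem:cubicstep} associates with $(\dd f^{(j-1)},\xi_j,R_{j-1},c_j)$. For a large frequency we obtain a smooth map $f^{(j)}$ with
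\begin{align*}
\|\dd f^{(j)}-\dd f^{(j-1)}\|&\leq C_2\delta/p,\\
H(\dd f^{(j)},R_j)&=H(\dd f^{(j-1)},R_{j-1})+c_j\xi_j^3+O(\rho^3\delta^3).
\end{align*}
By \eqref{eq:stay}, the hypotheses of Lemma~\ref{lem:cubicstep} hold at every step, and $f^{(p)}$ satisfies \eqref{eq:stay} with $\delta/2$ in place of $\delta$. Summing over $j$ gives
\[
\|g-H(\dd f^{(p)},R_p)\|\leq\kappa\delta^3/16+C\rho^3\delta^3,
\]
with $C$ independent of $\rho$ and $\delta$. We fix $\rho$ so that $C\rho^3\leq\kappa/16$. Then $f^{(p)}$ is $(\delta/2)$-admissible.

The construction therefore continues for all $k$. The frequencies can be chosen so that the $C^0$ changes have sum less than $\ep/2$. The maps converge in $C^1$ to a map $F$ with $\|\dd F-A_0\|\leq\rho$, which is regular since $\rho$ is small. Passing to the limit in the admissibility condition gives $g=H(\dd F,0)=h(\dd F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
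Let $x_1,\ldots,x_m$ be the coordinates on $\R^m$, and put $x_0=-x_1-\cdots-x_m$. Since $\sum_{i=0}^mx_i=0$, we have $\sum_{i\neq j}x_i^2x_j=-\sum_ix_i^3$. Hence
\[
\sum_{0\leq i<j\leq m}(x_i+x_j)^3=(m-3)\sum_{i=0}^mx_i^3 .
\]
Consider the $\binom{m+2}2$ linear forms $x_i+x_j$ and $-(m-3)^{1/3}x_i$. Their cubes sum to zero, and their squares span all quadratic forms because $m\neq3$. Composing them with the immersion gives a regular map $w$ that induces $0$. By Theorem~\ref{thm:codim}, for large $K$ the form $K^{-3}g$ is induced by a $C^1$ map $F$ with one more component. Then $KF$ induces $g$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

We return to an arbitrary degree $d\geq3$.

\subsection{An identity among powers of linear forms}

\begin{lem}\label{lem:identity}
For $m\geq d+1$ there is a list of linear forms $\ell_i$ on $\R^m$ and signs $\tau_i$, of length
\[
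l(m)\leq\binom m{d-1}+C_d\,m^{d-2},
\]
such that $\sum_i\tau_i\ell_i^d=0$ and the $\ell_i^{d-1}$ span all forms of degree $d-1$ on $\R^m$.
\end{lem}
\begin{proof}
For $I\subseteq\{1,\ldots,m\}$ let $x_I=\sum_{i\in I}x_i$, and define
\[
G(j)=\binom mj^{-1}\sum_{|I|=j}x_I^d,\qquad0\leq j\leq m .
\]
Consider a monomial of degree $d$ that involves exactly $e$ distinct variables. Its coefficient in $G(j)$ is a multinomial coefficient times the proportion of $j$-element sets containing those variables. This proportion is
\[
\frac{j(j-1)\cdots(j-e+1)}{m(m-1)\cdots(m-e+1)} .
\]
Thus $G$ is a polynomial in $j$ of degree at most $d$. Its divided difference at the $d+2$ distinct points of $\mathcal N=\{0,1,\ldots,d-1,m-1,m\}$ vanishes, which means that
\[
\sum_{j\in\mathcal N}\;\prod_{j'\in\mathcal N\setminus\{j\}}(j-j')^{-1}\;G(j)=0 .
\]
This is a linear relation among the powers $x_I^d$ with $|I|\in\mathcal N$, and all of its coefficients are nonzero. Rescaling the $x_I$ turns the coefficients into signs. There are $\binom m{d-1}$ terms with $|I|=d-1$. There are $O_d(m^{d-2})$ other terms, since $d\geq3$.

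For each set of $d-2$ variables, choose $O_d(1)$ linear forms in these variables whose $(d-1)$-th powers span all forms of degree $d-1$ in them. Append each of these linear forms twice, with opposite signs. This preserves the relation and adds $O_d(m^{d-2})$ terms. The span of the $(d-1)$-th powers now contains every monomial that involves at most $d-2$ variables. Modulo such monomials, $x_I^{d-1}$ equals $(d-1)!\prod_{i\in I}x_i$ when $|I|=d-1$. Hence the span contains all monomials of degree $d-1$.
\end{proof}

\subsection{Small balanced maps that induce zero}

We use R\"odl's theorem \cite{Ro} in the following form. For fixed $k>t\geq1$, the least number of $k$-element subsets of $\{1,\ldots,n\}$ such that every $t$-element subset lies in one of them is $(1+o(1))\binom nt/\binom kt$ as $n\to\infty$.

\begin{prop}\label{prop:null}
There is an even integer $q_0=q_0(n,d)=(1+o(1))\,n^{d-1}/(d-1)!$ with the following property. Suppose $q=q_0$ and half of the signs are positive. Then for every $M$ there are a compact set $\KK\subseteq E$ of balanced jets with $h|_\KK=0$, and smooth maps $u_\lambda\colon M\to\R^{q_0}$, $\lambda\geq1$, such that $\dd u_\lambda$ takes values in $\KK$ and $\|u_\lambda\|\leq C/\lambda$.
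\end{prop}
\begin{proof}
Fix $k\geq d$. Let $P$ be the least number of subsets of $\{1,\ldots,n\}$ of size at most $k$ such that every subset of size at most $d-1$ lies in one of them. A monomial of degree $d-1$ involves at most $d-1$ variables. The corresponding tuples of coordinate covectors, padded with zeros if necessary, therefore satisfy the hypothesis of Lemma~\ref{lem:gp} with $j=d-1$. Adding one more map if needed, we obtain an even number $P'\leq P+n+1$ of smooth maps $\phi_\beta\colon M\to\R^k$ with
\begin{equation}\label{eq:span}
\sum_{\beta=1}^{P'}S^{d-1}[\dd\phi_\beta(x)]=S_x^{d-1}\qquad\text{for all }x\in M.
\end{equation}
The same lemma gives $P''=s_{d-2}+n$ smooth functions $\chi_\alpha$ such that the $(\dd\chi_\alpha)^{d-2}$ span $S^{d-2}_x$ everywhere.

The torus $\T^k$ embeds in $\R^{k+1}$. Indeed, one can place an embedded $\T^{k-1}$ in an open half-space of $\R^k$ and rotate it about the boundary hyperplane. Let $\Phi\colon\R^k\to\R^{k+1}$ be the resulting periodic immersion, and let $(\ell_i,\tau_i)$ be given by Lemma~\ref{lem:identity} with $m=k+1$. The components of $u_\lambda$ are the following two families:
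\begin{itemize}
\item the functions $\lambda^{-1}\ell_i\big(\Phi(\lambda\phi_\beta)\big)$ for all $i$ and $\beta$, with the signs $(-1)^\beta\tau_i$;
\item four copies of each of the functions $\lambda^{-1}\cos(\lambda\chi_\alpha)$ and $\lambda^{-1}\sin(\lambda\chi_\alpha)$, with the signs $+,+,-,-$.
\end{itemize}
Half of the signs are positive because $P'$ is even, and $\|u_\lambda\|\leq C/\lambda$. The differentials of the components have the form
\[
\ell_i\big(D\Phi(\theta_\beta)\,\dd\phi_\beta(x)\big),\qquad-\sin\theta'_\alpha\;\dd\chi_\alpha(x),\qquad\cos\theta'_\alpha\;\dd\chi_\alpha(x).
\]
Let $\KK$ be the set of all jets of this form as $x\in M$, $\theta_\beta\in\T^k$ and $\theta_\alpha'\in\R/2\pi\Z$ vary independently. It is compact, does not depend on $\lambda$, and contains all values of $\dd u_\lambda$.

Let $A\in\KK$. In the first family the terms with a given $\beta$ contribute zero to $h(A)$, by Lemma~\ref{lem:identity}. In the second family the terms cancel in groups of four. Thus $h(A)=0$.

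Since $D\Phi(\theta_\beta)$ is injective, the $k+1$ entries of $D\Phi(\theta_\beta)\,\dd\phi_\beta(x)$ span the same space of covectors as the entries of $\dd\phi_\beta(x)$. The $(d-1)$-th powers of the entries of $A$ with index $\beta$ therefore span $S^{d-1}[\dd\phi_\beta(x)]$. By \eqref{eq:span}, $A$ is regular.

Next consider a group of four equal entries $a$ in the second family. The vectors $(1,-1,0,0)$ and $(0,0,1,-1)$, extended by zero, lie in $\ker L_A$, and $Q_A$ takes the values $2a^{d-2}$ and $-2a^{d-2}$ on them. For each $\alpha$, at least one of $\sin\theta'_\alpha$ and $\cos\theta'_\alpha$ is nonzero. Hence every real multiple of $(\dd\chi_\alpha)^{d-2}$ is a value of $Q_A$ on $\ker L_A$, and $A$ is balanced.

The number of components is $P'\,l(k+1)+8P''$, and it depends only on $n$, $d$ and $k$. Let $q_0$ be its minimum over $k\geq d$. For fixed $k$, the contributions $(n+1)\,l(k+1)$ and $8P''$ are $o(n^{d-1})$, since $d\geq3$. R\"odl's theorem with $t=d-1$ thus gives
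\[
\limsup_{n\to\infty}\frac{q_0}{\binom n{d-1}}\leq\frac{\binom{k+1}{d-1}+C_d(k+1)^{d-2}}{\binom k{d-1}}\qquad\text{for every }k\geq d .
\]
The right hand side tends to $1$ as $k\to\infty$. Regularity gives $q_0\geq s_{d-1}$, and the asymptotic formula follows.
\end{proof}

\subsection{The Approximation Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Set $q(n,d)=q_0+2n+2$. If $d$ is odd, reflecting coordinates of $\R^q$ lets us change the signs at will. In either parity we can therefore split $\R^q=\R^{q_0}\times\R^{q-q_0}$ so that half of the signs on the first factor are positive. Write $h=h'+h''$ accordingly. After a preliminary approximation we may assume that $f_0=(v,w)$ is smooth.

Since $q-q_0\geq2n+1$, Whitney's theorem gives a smooth embedding $\tilde w$ with $\|\tilde w-w\|_{C^1}<\ep/2$. The form $g'=g-h''(\dd\tilde w)$ is bounded independently of $\ep$.

Let $\KK$ and $u_\lambda$ be given by Proposition~\ref{prop:null}, and let $\delta_*$ be the constant of the Main Lemma for $\KK$. For $K\geq1$ put $f=u_\lambda+K^{-1}v$. Then $\dd f$ takes values in $\KK_{\|\dd v\|/K}$. Since $h'$ vanishes on the compact set $\KK$,
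\[
\|K^{-d}g'-h'(\dd f)\|\leq C/K,
\]
with $C$ independent of $\lambda$, $K$ and $\ep$. Fix $K$ so large that both $\|\dd v\|/K$ and $C/K$ are at most $\delta_*$. Then fix $\lambda$ with $\|u_\lambda\|<\ep/(4K)$.

The Main Lemma yields a regular $C^1$ map $F'$ with $h'(\dd F')=K^{-d}g'$ and $\|F'-f\|\leq\ep/(4K)$. The map $F=(KF',\tilde w)$ induces $g$ and satisfies $\|F-f_0\|<\ep$. It is regular because $F'$ is, and it is an embedding because $\tilde w$ is. Finally, $\KK$, $K$, $\delta_*$ and $C_*$ do not depend on $\ep$ when $f_0$ is smooth, which gives the bound on $\dd F$.
\end{proof}

\subsection{Lower bounds and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) If $qn<s_d$, the polynomial map $h\colon E_x\to S^d_x$ is not onto, by Sard's theorem. Take any smooth form whose value at $x$ lies outside its image.

(b) In a chart, the $j$-jet of $h(\dd f)$ at a point is a polynomial function of the $(j+1)$-jet of $f$. The jets obtained in this way form a semialgebraic set of codimension at least
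\[
s_d\binom{n+j}n-q\binom{n+j+1}n .
\]
Since $q<s_d$, this exceeds $n$ for large $j$. By Thom's transversality theorem, the $j$-jet of a generic smooth form avoids this set at every point.

(c) Work in a chart around the given point $x_0$. Let $\LL_A$ be the derivative of $h$ at $A$, and put $\LL_0=\LL_{\dd F(x_0)}$. For nonzero $y$ and $\xi$, the hypothesis gives
\begin{equation}\label{eq:elliptic}
\LL_0(y\otimes\xi)=d\cdot\xi\,L_{\dd F(x_0)}(y)\neq0 .
\end{equation}
The constant coefficient operator $u\mapsto\LL_0\,\dd u$ thus has injective symbol. By the Mikhlin multiplier theorem there is a constant $C_3$ such that $\|\dd u\|_{L^{2n}}\leq C_3\|\LL_0\,\dd u\|_{L^{2n}}$ for all compactly supported $C^1$ maps $u$.

Let $u_\tau$ and $g_\tau$ be the difference quotients of $F$ and of $g=h(\dd F)$ with step $\tau$ in a coordinate direction $e$. Then
\[
\LL^\tau(x)\,\dd u_\tau=g_\tau,\qquad\LL^\tau(x)=\int_0^1\LL_{(1-s)\dd F(x)+s\,\dd F(x+\tau e)}\,\dd s .
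\]
By continuity of $\dd F$, we have $|\LL^\tau-\LL_0|\leq1/(2C_3)$ on a small ball around $x_0$ for all small $\tau$. For a cutoff $\zeta$ supported in this ball it follows that
\[
\|\dd(\zeta u_\tau)\|_{L^{2n}}\leq2C_3\,\|\zeta g_\tau+\LL^\tau(u_\tau\otimes\dd\zeta)\|_{L^{2n}} .
\]
The right hand side stays bounded as $\tau\to0$. Hence $F\in W^{2,2n}\subseteq C^{1,1/2}$ near $x_0$.

Each derivative $u=\partial_eF$ is now a weak solution of
\[
\operatorname{div}\big(\LL_{\dd F}^*\LL_{\dd F}\,\dd u\big)=\operatorname{div}\big(\LL_{\dd F}^*\,\partial_eg\big).
\]
By \eqref{eq:elliptic}, this system satisfies the Legendre--Hadamard condition near $x_0$. If $F\in C^{j,1/2}$ with $j\geq1$, its coefficients and data are of class $C^{j-1,1/2}$. Interior Schauder theory \cite[Chapter 5]{GM} then gives $u\in C^{j,1/2}$, that is, $F\in C^{j+1,1/2}$. By induction $F$ is smooth near $x_0$.

(d) Let $V$ be the span of the powers $(\omega\cdot x)^d$ with $\omega\in\{\pm1\}^n$. For $|I|=d$ we have
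\[
\sum_\omega\Big(\prod_{i\in I}\omega_i\Big)(\omega\cdot x)^d=2^n\,d!\prod_{i\in I}x_i,
\]
so $\dim V\geq\binom nd$. The positive combinations of these powers have nonempty interior in $V$. We can thus choose one such combination $g$ that is not in the span of fewer than $\dim V$ of the powers.

The polynomial $\Pi(a)=|a|^{d-4}\sum_{i<j}(a_i^2-a_j^2)^2$ on $\R^n$ is homogeneous of degree $d$, so it is a linear functional of $(a\cdot x)^d$. It is non-negative and vanishes exactly on the lines $\R\omega$. If $g=\sum_k(a^{(k)}\cdot x)^d$, applying this functional gives $\sum_k\Pi(a^{(k)})=0$. Every $a^{(k)}$ is then a multiple of some $\omega$, so there are at least $\dim V$ terms.
\end{proof}

\subsection{Statistical models with few outcomes}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
In the variables $y_i=3\pi_i^{1/3}$, the conditions \eqref{eq:stat} and $\sum_i\pi_i=1$ become
\[
\mathfrak g=\frac13\sum_iy_i\,(\dd y_i)^2,\qquad T=\sum_i(\dd y_i)^3,\qquad\frac1{27}\sum_iy_i^3=1 .
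\]
We use three groups of outcomes, which supply the cubic form, the total mass and the metric in turn.

Apply Theorem~\ref{thm:approx} with $d=3$ and $f_0=0$. For each small $\ep$ it gives a $C^1$ map $F$ into $\R^{q(n,3)}$ that induces $T$, with $\|F\|<\ep$ and with $\|\dd F\|$ bounded independently of $\ep$. The first group is $y_i=2\ep+F_i>0$. It contributes exactly $T$ to the cubic form and $O(\ep)$ to the metric. Its total mass $\mu$ is a $C^1$ function with $\|\mu\|_{C^1}=O(\ep^2)$.

The second group consists of two outcomes with $y=2+\tau$ and $y=1-\tau$. It contributes nothing to the cubic form, whatever the function $\tau$ is. Its mass $\big((2+\tau)^3+(1-\tau)^3\big)/27$ has value $1/3$ and derivative $1/3$ at $\tau=0$. For small $\ep$ we can therefore choose a function $\tau$ with $\|\tau\|_{C^1}=O(\ep^2)$ so that this mass equals $1/3-\mu$. The first two groups then have constant total mass $1/3$, and they contribute a continuous quadratic form $\mathfrak g_1=O(\ep)$. Fix $\ep$ so that $\mathfrak g-\mathfrak g_1$ is positive definite.

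For the third group, consider the open triangle of positive vectors $(\pi_1,\pi_2,\pi_3)$ with sum $2/(6n+3)$, equipped with the two forms in \eqref{eq:stat}. At the barycenter, the cubic form on the tangent plane $v_1+v_2+v_3=0$ is a positive multiple of $v_1v_2v_3$. It has a simple zero in the direction $(1,-1,0)$. By the implicit function theorem there is a smooth vector field near the barycenter, of unit length in the Fisher metric, on which the cubic form vanishes. Let $c$ be an embedded integral curve of this field, defined on an open interval $I$. It pulls the Fisher metric back to the Euclidean metric on $I$, and the cubic form back to zero.

Nash's theorem \cite{Na1} states that a strictly short smooth embedding of a closed $n$-manifold with a continuous Riemannian metric into $\R^q$, $q\geq n+2$, is a uniform limit of $C^1$ isometric embeddings. Applied to a sufficiently small Whitney embedding, it gives a $C^1$ isometric embedding $e$ of $(M,\mathfrak g-\mathfrak g_1)$ into $I^{2n+1}$. The third group consists of the $3(2n+1)$ probabilities $c(e_1),\ldots,c(e_{2n+1})$. It has mass $2/3$, and it contributes $\mathfrak g-\mathfrak g_1$ to the metric and zero to the cubic form.

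The three groups together have $q(n,3)+6n+5$ outcomes, total mass one, and satisfy \eqref{eq:stat}. The resulting map is an embedding because the third group already is one.
\end{proof}

\end{document}
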